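\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\ost}{\omega_{\mathrm{std}}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}
\title{Sharp ball packings of disk prequantization bundles in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
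\maketitle

\begin{abstract}
The disk prequantization bundle of an integral symplectic manifold has fibers of
area one. When the base is a surface, G. Chen proved that every symplectic ball in
it has capacity at most one. We show that this bound and the volume are the only
obstructions to packing by balls of arbitrary sizes, for the following bases:
surfaces of positive genus, all K\"ahler manifolds of complex dimension two,
higher dimensional K\"ahler manifolds with Seshadri constant at least one, and
arbitrary bases of dimension at least four whose form has been multiplied by a
large integer. The main step is a packing theorem for arbitrary convex moment
bodies, which extends the recent solution of the Siegel--Yao conjecture. It also
solves the ball packing problem for polydisks of dimension at least six.
\end{abstract}

\section{Introduction and Main results}

Let $B^{2n}(r):=\{z\in\CC^n \mid \pi|z|^2\le r\}$ be the closed ball of capacity
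$r$. A \textbf{ball packing} of a $2n$-dimensional symplectic manifold $X$ is a
symplectic embedding $\bigsqcup_{i=1}^kB^{2n}(r_i)\hookrightarrow X$. Embeddings
of compact sets are always assumed to extend to a neighborhood. In dimension
four, the packings of rational and ruled surfaces are understood through the work
of M. Gromov, D. McDuff, L. Polterovich and P. Biran \cite{Gr,MP,Bi1}, and
O. Buse, R. Hind and E. Opshtein \cite{BHO} showed that sufficiently small balls
in a closed manifold are obstructed only by volume. In higher dimensions, Buse
and Hind \cite{BH} proved the latter statement for equal balls in rational
manifolds. Recently OpenAI \cite{OA} proved the conjecture of K. Siegel and
Y. Yao \cite{SY}: for $n\ge3$, the packings of a ball are obstructed only by
volume and by Gromov's two ball theorem.

G. Chen \cite{C1} studied the packings of the disk prequantization bundle of a
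closed surface. Using embedded contact homology (ECH), he proved that they
satisfy $\sum_{i=1}^k r_i\le k$; in particular the Gromov width is at most one.
The ECH spectrum of the boundary has since been determined in every genus by
Chen \cite{C2} and G. Beiner \cite{Be}. These results provide obstructions. Our
aim is to decide exactly which packings exist, and to allow bases of any
dimension.

The bundles are defined as in \cite{C1}. Let $(\Sigma,\omega_\Sigma)$ be a closed
connected symplectic manifold of dimension $2m$ with integral symplectic class.
Put
\[
n:=m+1,\qquad \sfd:=\int_\Sigma\omega_\Sigma^m .
\]
Let $\pi_E:E\to\Sigma$ be a Hermitian line bundle with
$c_1(E)=-[\omega_\Sigma]$ and radius function $\rho$. Choose a unitary connection
whose angular form $\alpha_\nabla$, normalized to have period one on the fibers,
satisfies $d\alpha_\nabla=\pi_E^*\omega_\Sigma$. Then
\[
\Omega:=\pi_E^*\omega_\Sigma+d(\rho^2\alpha_\nabla)
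\]
is a symplectic form on $E$. The disk bundle $DE_b:=\{\rho^2\le b\}$ has fibers
of area $b$ and volume $((1+b)^n-1)\sfd/n!$. The \textbf{disk prequantization
bundle} is $DE:=DE_1$. If $\Sigma$ is a surface, then $-\sfd$ is the Euler number
of $E$.

If $\omega_\Sigma$ is K\"ahler, then $[\omega_\Sigma]=c_1(L)$ for an ample line
bundle $L$, and the \textbf{Seshadri constant} is
\[
\epsilon(\Sigma):=\sup_{x\in\Sigma}\epsilon(L,x),\qquad
\epsilon(L,x):=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC},
\]
where $C$ runs over the irreducible complex curves through $x$.

We can now state the results.

\begin{thm}\label{thm1}
Assume that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\Sigma$ is a surface of positive genus;
\item $\omega_\Sigma$ is K\"ahler and $m=2$;
\item $\omega_\Sigma$ is K\"ahler, $m\ge3$ and $\epsilon(\Sigma)\ge1$;
\item $m\ge2$ and $\omega_\Sigma=N\omega_0$, where $\omega_0$ is any integral
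symplectic form and the integer $N$ exceeds a constant depending on
$(\Sigma,\omega_0)$.
\end{enumerate}
Then $\bigsqcup_{i=1}^kB^{2n}(r_i)\hookrightarrow(\Int DE,\Omega)$ if and only if
\begin{equation}\label{eq:main}
\max_i r_i<1\qquad\mbox{and}\qquad\sum_{i=1}^kr_i^n<(2^n-1)\sfd .
\end{equation}
In particular, the Gromov width of $DE$ is exactly $1$, and $k$ equal balls can
fill an arbitrarily large fraction of $DE$ if and only if $k\ge(2^n-1)\sfd$.
\end{thm}

For thinner disk bundles, no assumption on the base is needed.

\begin{thm}\label{thm2}
For every $(\Sigma,\omega_\Sigma)$ with $m\ge2$ there is $b_0>0$ such that, for
$0<b\le b_0$, we have $\bigsqcup_{i=1}^kB^{2n}(r_i)\hookrightarrow\Int DE_b$ if
and only if
\[
\max_i r_i<b\qquad\mbox{and}\qquad\sum_{i=1}^kr_i^n<((1+b)^n-1)\sfd .
\]
If $\omega_\Sigma$ is K\"ahler, one can take $b_0=1/(2m-1)$.
\end{thm}

Both theorems rest on a result about convex bodies, that is, compact convex sets
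with nonempty interior. We say that a lattice polytope $\Theta\subset\R^n$ has
\textbf{positive genus} if there are Laurent polynomials $g_1,\dots,g_{n-1}$ with
exponents in $\Theta$ and an irreducible algebraic curve $C\subset(\CC^*)^n$ of
positive geometric genus, such that the $g_j$ vanish on $C$ and
$dg_1\wedge\dots\wedge dg_{n-1}$ is nonzero at some point of $C$. For $n\ge3$,
the cube $[0,1]^n$ and the truncated simplex
\[
\Theta_n:=\{p\in\R^n_{\ge0}\mid p_1+\dots+p_n\le2,\ p_n\le1\}
\]
have positive genus (Lemma \ref{lem:examples}). Write $\TT:=\R/\Z$.

\begin{thm}\label{thm3}
Let $n\ge2$, and let $\Delta\subset\R^n$ be a convex body which contains a
translate of a lattice polytope of positive genus. If $\max_i r_i<1$ and
$\sum_i r_i^n<n!\vol(\Delta)$, then
\[
\bigsqcup_{i=1}^kB^{2n}(r_i)\hookrightarrow
\Big(\Int\Delta\times\TT^n,\ \sum_j dp_j\wedge d\theta_j\Big).
\]
\end{thm}

\begin{thm}\label{thm4}
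\begin{enumerate}
\item Let $n\ge3$. Balls of capacities $r_1,\dots,r_k$ pack the open polydisk
with factors of areas $a_1\le\dots\le a_n$ if and only if $\max_i r_i<a_1$ and
$\sum_i r_i^n<n!\,a_1\cdots a_n$.
\item For every $(\Sigma,\omega_\Sigma)$ with $m\ge3$ there is $r_0>0$ such that
$\bigsqcup_iB^{2m}(r_i)\hookrightarrow\Sigma$ whenever $\max_i r_i<r_0$ and
$\sum_i r_i^m<\sfd$. If $\omega_\Sigma$ is K\"ahler, one can take
$r_0=\epsilon(\Sigma)/2$.
\end{enumerate}
\end{thm}

The factor $1/2$ is optimal, by the two ball theorem in $\mathbb{CP}^m$. The one
base in \cite{C1} not covered by Theorem \ref{thm1} is the sphere, and it is a
true exception.

\begin{thm}\label{thm5}
Let $\Sigma$ be the two-sphere, and let $X$ be the closed ruled surface obtained
by collapsing the boundary circles of $DE$. A collection of balls packs $\Int DE$
if and only if it packs $X$. Every packing by $3\sfd+1$ balls satisfies
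$\sum_i r_i<3\sfd$, so the conditions (\ref{eq:main}) are not sufficient.
\end{thm}

\begin{remark}
Biran \cite{Bi1} showed that packings of closed ruled surfaces are governed by
the volume and the exceptional classes. Thus Theorems \ref{thm1}(a) and
\ref{thm5} settle the packing problem for all the bundles in \cite{C1}. Theorem
\ref{thm1}(a) is the open analogue of Biran's criterion for irrational ruled
surfaces, and Theorem \ref{thm5} uses only standard four-dimensional methods.
Our main contribution is in dimension at least six.
\end{remark}

\begin{remark}
The closest earlier work is \cite{OA}, which packs a ball and a spherical shell.
This covers Theorem \ref{thm1} for $\Sigma=\mathbb{CP}^m$ with $\sfd=1$. Both
targets are special cases of Theorem \ref{thm3}: the unit simplex contains
$\frac12\Theta_n$, and for $\frac12\le r<1$ the moment polytope of the shell
$\{r\le\pi|z|^2\le1\}$ contains $(1-r)\Theta_n$ after an integral affine change
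of coordinates. For many equal balls in a projective manifold, the stronger
algebraic statement that the multipoint Seshadri constant is maximal is proved in
\cite{OA2}; see \cite{NO} for related work with Newton--Okounkov bodies. In
Theorem \ref{thm4} the balls may be unequal and the bound on their size is sharp.
\end{remark}

\begin{remark}
The inequality $\epsilon(\Sigma)\ge1$ holds whenever $L$ is globally generated
\cite[Chapter 5]{La}, for instance on toric manifolds and flag manifolds. L. Ein,
O. K\"uchle and R. Lazarsfeld \cite{EKL} conjecture that it always holds, which
would give Theorem \ref{thm1} for every K\"ahler base other than the sphere. We
do not know whether Theorem \ref{thm1} holds for every symplectic base with
$m\ge2$.
\end{remark}

\paragraph{Idea of the proof}
We use the following mechanism from \cite{OA}. Consider a bundle with toric
fibers over a surface with a handle, and suppose that the area of the base is a
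concave function of the moment coordinates. A Hamiltonian monodromy around the
handle can redistribute this area among the moment levels, so that only its
integral matters. Lemmas \ref{lem:realize}, \ref{lem:compare} and
\ref{lem:handle} below are versions of results in Sections 2 and 3 of \cite{OA},
and the ideas in their proofs belong to that paper. We prove them because we need
slightly different statements.

In \cite{OA} such bundles are found inside the ball and the shell by explicit
degenerations. The new step here finds them for an arbitrary convex body
$\Delta$. We expand the Laurent polynomials with exponents in $N\Delta$ along the
curve $C$ and keep the initial terms. The limit cannot be computed in general,
but three facts suffice. A dimension count shows that almost no volume is lost.
The products of the $g_j$ show that the fibers are large enough for the balls.
Finally, a rearrangement moves the unknown fiber polytope into the corner of the
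orthant. This proves Theorem \ref{thm3}. We then fill $\Sigma$ by a convex toric
chart, following Opshtein \cite{Op}, K. Kaveh \cite{Ka} and D. Witt Nystr\"om
\cite{WN}. Over this chart $DE$ is toric, and its moment body contains
$r\Theta_n$ with $r$ close to $1$.

\section{Preliminaries}

\paragraph{Notation}
On $\CC^m$ put $p_j=\pi|w_j|^2$, $\theta_j=\frac1{2\pi}\arg w_j$ and $\mu(w)=p$,
so that $\ost=\sum_j dp_j\wedge d\theta_j$. For an open set $O\subset\R^m$, the
same formula defines $\ost$ on $O\times\TT^m$. Translating $O$ does not change
this manifold, and it equals $\mu^{-1}(O)$ if $O\subset\R^m_{>0}$. We write
$|p|=\sum_jp_j$ and $\Delta^m(r)=\{p\in\R^m_{\ge0}\mid |p|\le r\}$. The group of
compactly supported Hamiltonian diffeomorphisms of $U$ is denoted by $\Ham_c(U)$.

Our constructions work equally well for ellipsoids. From now on, $\cE$ is a
disjoint union of ellipsoids
$\{\sum_{j=1}^n\pi|z_j|^2/a_{ij}\le1\}$, $1\le i\le k$. Its \textbf{width} is the
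maximum of the $a_{ij}$ with $j\le m=n-1$. For balls, the width is $\max_ir_i$.
The functions
\begin{equation}\label{eq:profile}
f_i(p):=a_{in}\max\Big\{0,\ 1-\sum_{j=1}^m p_j/a_{ij}\Big\},\qquad p\in\R^m_{\ge0},
\end{equation}
are convex, and $\sum_i\int f_i=\vol(\cE)$. If $\cE$ has width $r$, then $f_i$
vanishes outside $\Delta^m(r)$, and the $i$-th ellipsoid lies in
$\{(w,z)\in\CC^m\times\CC\mid\mu(w)\in\Delta^m(r),\ \pi|z|^2\le f_i(\mu(w))\}$.

\begin{lemma}\label{lem:stable}
Let $Z$ be a finite disjoint union of convex bodies in $\R^{2l}$, and let
$\varphi$ be a smooth embedding of $Z$ into a $2l$-dimensional symplectic
manifold $(W,\omega)$. Suppose that closed $2$-forms $\omega_t$ converge to
$\omega$ in $C^\infty$ on a neighborhood of $\varphi(Z)$ as $t\to0$. Then for
small $t$ there is an embedding $\varphi_t$ of $Z$ into this neighborhood with
$\varphi_t^*\omega_t=\varphi^*\omega$.
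\end{lemma}
\begin{proof}
On slightly larger convex bodies, $\varphi^*(\omega_t-\omega)$ has a radial
primitive which tends to zero. For small $t$, the Moser flow of the linear path
from $\varphi^*\omega$ to $\varphi^*\omega_t$ therefore exists near $Z$ up to
time one.
\end{proof}

We will also use that, for compact convex subsets $K$ of a fixed cube in $\R^l$,
\begin{equation}\label{eq:lattice}
N^{-l}\,\#(NK\cap\Z^l)\le\vol\big(K+[0,1/N]^l\big)\le\vol(K)+O(1/N),
\end{equation}
uniformly in $K$. Indeed, adding a segment of length $1/N$ increases the volume
by $1/N$ times the volume of a projection.

\paragraph{Bundles over a surface}
Let $S$ be an oriented surface. A \textbf{positive family} is a smooth family of
$1$-forms $\gamma_p$ on $S$ with $d_S\gamma_p>0$. We regard it as a $1$-form
$\gamma$ on $S\times O\times\TT^m$, or on $S\times U$ for a torus invariant open
set $U\subset\CC^m$. We have
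\begin{equation}\label{eq:toric}
\ost+d\gamma=\sum_jdp_j\wedge(d\theta_j+\partial_{p_j}\gamma)+d_S\gamma,
\qquad(\ost+d\gamma)^n=n\,\ost^m\wedge d_S\gamma .
\end{equation}
Hence $\ost+d\gamma$ is symplectic.

Suppose that $S$ is compact and connected with one boundary circle. Fix a
$1$-form $\beta$ with $d\beta>0$, $\beta|_{\partial S}>0$ and $\int_Sd\beta=1$.
For a positive smooth function $A$ on a symplectic manifold $(F,\omega_F)$, put
\[
W(F,A):=\big(S\times F,\ \omega_F+d(A\beta)\big).
\]

\begin{lemma}\label{lem:normal}
\begin{enumerate}
\item Let $\gamma_p$, $p\in O$, be a positive family and
$A(p):=\int_Sd_S\gamma_p$. Then $(S\times O\times\TT^m,\ost+d\gamma)$ is
symplectomorphic to $W(O\times\TT^m,A)$.
\item If $\iota:F'\to F$ is a symplectic embedding and $0<A'\le A\circ\iota$,
then $W(F',A')$ embeds symplectically into $W(F,A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $\gamma_p-A(p)\beta$ has integral zero over $\partial S$, there is a
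smooth function $g$ on $S\times O$ such that $\gamma':=\gamma-d_Sg$ agrees with
$A\beta$ on $T\partial S$. In the coordinates $\theta_j+\partial_{p_j}g$, the
symplectic form becomes $\ost+d\gamma'$. Let $\gamma^s$ be the linear path from
$\gamma'$ to $A\beta$. By (\ref{eq:toric}), its Moser vector field preserves $p$,
and its $S$-component $Y$ satisfies $\iota_Yd_S\gamma^s=-\partial_s\gamma^s$.
Thus $Y$ is tangent to $\partial S$, and the flow exists up to time one.

(2) Let $\lambda^t$, $t\le0$, be the Liouville flow of $\beta$, and put
$t(w)=\log(A'(w)/A(\iota w))$. As $\beta$ vanishes on the Liouville vector field,
the embedding $(x,w)\mapsto(\lambda^{t(w)}(x),\iota w)$ pulls $A\beta$ back to
$A'\beta$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $S'$ be a compact connected oriented surface. Suppose that a positive family
with compact parameter set is given near $\partial S'$, and that each of its
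members has positive integral over $\partial S'$. Then its germ along
$\partial S'$ extends to a positive family on $S'$.
\end{lemma}
\begin{proof}
Take any smooth extension $\tilde\gamma$ and an area form $\sigma$. Let
$0\le\chi\le1$ equal $1$ near $\partial S'$, with support so small that
$d\tilde\gamma>0$ on it and $\int\chi\,d\tilde\gamma<\int_{\partial S'}\tilde\gamma$
for all parameters. There is a unique positive function $c$ of the parameter for
which the area form $\chi\,d\tilde\gamma+c(1-\chi)\sigma$ has the same integral
as $d\tilde\gamma$. The difference of these two forms is supported in a fixed
compact subset of $\Int S'$. So it has a primitive which vanishes near
$\partial S'$ and is smooth in the parameter. Add this primitive to
$\tilde\gamma$.
\end{proof}

\paragraph{K\"ahler potentials}
We normalize $dd^c=\frac i{2\pi}\partial\bar\partial$. With $u_j=\log|w_j|^2$,
this gives $d^cu_j=d\theta_j$. Let $C$ be a Riemann surface or a point. Let
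$\cA\subset\R^m$ be a finite set such that $O:=\Int\conv(\cA/N)$ is nonempty, and
let $H_\alpha$ be positive smooth functions on $C$. On $C\times(\CC^*)^m$
consider
\begin{equation}\label{eq:potential}
\Phi=\frac1N\log\sum_{\alpha\in\cA}H_\alpha(x)e^{\langle\alpha,u\rangle}.
\end{equation}
For fixed $x$, the Hessian in $u$ is positive definite and
$u\mapsto p:=\partial_u\Phi$ is a diffeomorphism $\R^m\to O$
\cite[Section 4.2]{Fu}. So $(x,p,\theta)$ identifies $C\times(\CC^*)^m$ with
$C\times O\times\TT^m$. Put
$\varphi_p(x):=\min_u(\Phi(x,u)-\langle p,u\rangle)$. At the minimizing $u$ we
have $d_x\varphi_p=d_x\Phi$, and therefore
\begin{equation}\label{eq:legendre}
d^c\Phi=\sum_jp_j\,d\theta_j+\gamma,\qquad\mbox{where }\gamma_p:=d^c\varphi_p .
\end{equation}
If $C$ is a point, then $\gamma=0$. If $C$ is a Riemann surface and $\Phi$ is
strictly plurisubharmonic, then $\gamma$ is a positive family by
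(\ref{eq:toric}).

\paragraph{Rearrangements}
For $\Delta\subset\R^m_{\ge0}$, let $\Delta^\circ$ be its interior relative to
$\R^m_{\ge0}$. A convex body $\Delta\subset\R^m_{\ge0}$ is \textbf{admissible} if
$p'\in\Delta^\circ$ whenever $p\in\Delta$, $p'\neq p$ and $0\le p_j'\le p_j$ for
all $j$. For example, $\Delta^m(R)$ is admissible.

Let $\Delta$ be admissible and write $p=(t,q)$ with $t=p_1$. The nonempty slices
of $\Delta$ are intervals $[0,\Lambda(q)]\times\{q\}$. The function $\Lambda$ is
upper semicontinuous by compactness and lower semicontinuous by admissibility.
For a continuous concave function $u$ on $\Delta$, define
\[
\cR_1u(t,q):=\max_{0\le c\le\Lambda(q)-t}\ \min\{u(c,q),\,u(c+t,q)\}.
\]
The inner minimum is the minimum of $u(\cdot,q)$ on $[c,c+t]$. So $\cR_1u$ is the
nonincreasing rearrangement of $u$ on each slice. It is continuous. It is concave
because it is a partial maximum of a concave function of $(c,t,q)$ on a convex
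set. If $u$ is nonincreasing in another variable, then so is $\cR_1u$.

Define $\cR_j$ in the same way and put $\cR:=\cR_m\cdots\cR_1$. The formula gives
the following properties.
\begin{enumerate}[label=\textbf{R.\arabic*}]
\item\label{R1} $\cR u$ is continuous, concave and nonincreasing in every
variable.
\item\label{R2} $\cR u$ and $u$ have the same distribution of values. In
particular they have the same integral and the same minimum.
\item\label{R3} $\cR$ is $1$-Lipschitz for the supremum norm.
\item\label{R4} If $u>0$ on a translate $v+\Delta^m(r)\subset\Delta$, then
$\cR u>0$ on $\Delta^m(r)$. (Take $c=v_j$ in the formula for $\cR_j$.)
\end{enumerate}

\begin{lemma}[cf. \cite{OA}]\label{lem:realize}
Let $\Delta$ be admissible, $U=\mu^{-1}(\Delta^\circ)$, $u$ continuous and
concave on $\Delta$, and $\eta>0$. There is $\phi\in\Ham_c(U)$ with
$u\circ\mu\circ\phi>(\cR u)\circ\mu-\eta$ on $\mu^{-1}(\Delta)$.
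\end{lemma}
\begin{proof}
By composing $m$ maps, it is enough to prove this with $u^*:=\cR_1u$ in place of
$\cR u$. Choose $0<\delta<\max\Lambda$ such that $u$ and $u^*$ change by less
than $\eta/2$ when $t$ changes by at most $\delta$. On the compact set
$Q:=\{\Lambda\ge\delta/2\}$, choose a smooth function $\ell$ with
$\Lambda-\delta/4<\ell<\Lambda$. Fix an integer $N>8\max\Lambda/\delta$.

\emph{Step 1: intervals.} For $c\in\R^{N-1}$ put $I_i(c)=[c_i,c_i+i/N]$ for
$1\le i<N$, and $I_N(c)=[0,1]$. Let $\mathcal C$ be the nonempty open convex set
of those $c$ with $I_i(c)\subset\Int I_{i+1}(c)$ for all $i<N$. We claim that
there is a smooth map $c:Q\to\mathcal C$ such that
\begin{equation}\label{eq:intervals}
u(\ell(q)y,q)>u^*(\Lambda(q)i/N,q)-\eta/2\qquad
\mbox{for } y\in I_i(c(q)),\ 1\le i<N .
\end{equation}
Fix $q$. The sets $\{y\in[0,1]\mid u(\Lambda y,q)\ge u^*(\Lambda i/N,q)\}$ are
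increasing intervals of length at least $i/N$. So they contain increasing
intervals of length exactly $i/N$. These define a point in the closure of
$\mathcal C$, and nearby points of $\mathcal C$ satisfy (\ref{eq:intervals}).
Condition (\ref{eq:intervals}) is open in $q$, and it is convex in $c$ because
$u$ is concave. A partition of unity proves the claim. The values of $c$ lie in
an open convex set $\mathcal C_0$ which is relatively compact in $\mathcal C$.

\emph{Step 2: planar maps.} Let $D\subset\CC$ be the open disk of area one. The
coordinates $(p,\theta)$ identify $D$ minus a radius with $(0,1)^2$. Choose
closed intervals $J_i\subset(0,1)$ of length close to one with
$J_i\subset\Int J_{i+1}$, and a smooth closed disk $B\subset[0,1]^2$ containing
$[\eta',1-\eta']^2$. Let $B_i(c)\subset D$ be the image of $B$ under the
coordinatewise increasing affine bijection $[0,1]^2\to I_i(c)\times J_i$. For
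small $\eta'$, we have $B_i(c)\subset\Int B_{i+1}(c)$ for all $c\in\mathcal C_0$,
and the area of $B_i(c)$ is a constant $b_i>(i-1)/N$.

Fix $c^0\in\mathcal C_0$. Two smooth closed disks of equal area in an open disk
are Hamiltonian isotopic. Applying this from the outermost disk inwards, we get
an element of $\Ham_c(D)$ which takes the round disk of area $b_i$ to $B_i(c^0)$
for every $i$. Next move the disks along the segment from $c^0$ to $c$. Their
areas are constant, so the normal velocity of each boundary circle corresponds to
an exact $1$-form on that circle. Extend the primitives of mean zero to disjoint
collars by cutoff functions. Concatenating the two isotopies, we obtain
Hamiltonians $G_{c,s}$, $s\in[0,1]$, smooth in $c$ and compactly supported in
$D$, whose time-one maps $\psi_c$ satisfy
\begin{equation}\label{eq:planar}
\pi|z|^2\le(i-1)/N\ \Longrightarrow\ \pi|\psi_c(z)|^2\in I_i(c)
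\qquad(1\le i<N).
\end{equation}

\emph{Step 3: the map $\phi$.} Let $\chi(q)$ be a cutoff function which equals
$1$ on $\{\Lambda\ge\delta\}$ and has compact support in the relatively open
subset $\{\Lambda>\delta/2\}$ of $\R^{m-1}_{\ge0}$. Let $\phi$ be generated by
\[
\chi(q)\,\ell(q)\,G_{c(q),s}\big(w_1/\sqrt{\ell(q)}\big),\qquad q=(p_2,\dots,p_m).
\]
This Hamiltonian has compact support in $U$. Its flow preserves $q$, and where
$\chi=1$ it acts on $w_1$ by the rescaled planar flow. Let $\mu(w)=(t,q)$ and
$\mu(\phi(w))=(t',q)$. If $t\ge\Lambda-\delta$, then
\[
u(t',q)\ge\min u(\cdot,q)=u^*(\Lambda,q)>u^*(t,q)-\eta .
\]
Otherwise $\chi(q)=1$. Let $i$ be the least integer with $t\le\ell(i-1)/N$. Then
$t\le\Lambda i/N$ and $\ell i/N<t+\delta/4<\ell$. Hence $i<N$ and
$\Lambda i/N<t+\delta/2$. Now (\ref{eq:planar}) and (\ref{eq:intervals}) give
$u(t',q)>u^*(t,q)-\eta$.
\end{proof}

\begin{lemma}[cf. \cite{OA}]\label{lem:compare}
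Let $\Delta$ and $U$ be as above. Let $P$ be continuous and concave on $\Delta$,
with $\int_\Delta P>0$ and $P>0$ on $\Delta\setminus\Delta^\circ$. Then there are
a smooth function $h$ on $\R^m$ and $\phi\in\Ham_c(U)$ with
$(h+P)\circ\mu\circ\phi>h\circ\mu$ on $\mu^{-1}(\Delta)$.
\end{lemma}
\begin{proof}
Let $\bar P>0$ be the mean of $P$. Choose $\lambda\in(0,1)$ with
$\frac\lambda{1-\lambda}\bar P+P(0)>0$. By \ref{R3} and the contraction
principle, there is a continuous concave $v$ with $v=\cR(\lambda v+P)$. By
\ref{R2}, the mean of $v$ is $\bar P/(1-\lambda)$. By \ref{R1},
$v(0)\ge\bar P/(1-\lambda)$.

We claim that $\min v>0$. Every point of $\Delta$ lies on a segment from $0$ to
$\Delta\setminus\Delta^\circ$. So the concave function $\lambda v+P$ attains its
minimum at a point $p_0\in\{0\}\cup(\Delta\setminus\Delta^\circ)$, and
$\min v=\lambda v(p_0)+P(p_0)$ by \ref{R2}. If $p_0=0$, this is positive by the
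choice of $\lambda$. Otherwise $(1-\lambda)\min v\ge P(p_0)>0$.

Lemma \ref{lem:realize} with $\eta=(1-\lambda)\min v$ gives $\phi$ such that
$(\lambda v+P)\circ\mu\circ\phi>v\circ\mu-\eta\ge\lambda v\circ\mu$. Take for $h$
a sufficiently close smooth approximation of $\lambda v$.
\end{proof}

\section{Construction of the packings}

In this section we prove Theorem \ref{thm3}, and then deduce Theorems \ref{thm1}
and \ref{thm2}.

\subsection{Packings over a surface with a handle}

\begin{lemma}[cf. \cite{OA}]\label{lem:handle}
Let $S$ be a compact connected oriented surface of positive genus with one
boundary circle. Let $\Delta$ be admissible and $U=\mu^{-1}(\Delta^\circ)$. Let
$a$ be continuous and concave and let $A$ be smooth, with $0<a<A$ on $\Delta$.
Suppose that $\cE$ has width $r$, that $\Delta^m(r)\subset\Delta^\circ$, and that
$\vol(\cE)<\int_\Delta a$. Then $\cE\hookrightarrow W(U,A\circ\mu)$.
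\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:compare} to $P=a-\sum_if_i$, with $f_i$ as in
(\ref{eq:profile}), to get $h$ and $\phi$. Choose smooth functions $g>P$ and
$F_i>f_i$ with $g+\sum_iF_i<A$ on $\Delta$. Call a triple $(h_0,h_1,\psi)$,
consisting of two smooth functions on $\Delta$ and $\psi\in\Ham_c(U)$,
\emph{good} if
\[
h_1\circ\mu\circ\psi>h_0\circ\mu\ \mbox{ on }\mu^{-1}(\Delta)
\qquad\mbox{and}\qquad h_1-h_0<A\ \mbox{ on }\Delta .
\]
The triple $(h,h+g,\phi)$ is good. For a constant $0<\delta<\min_\Delta A$, the
triple $(0,\delta,\psi)$ is good for every $\psi$. For fixed $\psi$, both
conditions are convex. Hence there is a smooth path of good triples
$(h_0^s,h_1^s,\phi^s)$, $s\in[0,1]$, from $(0,\delta,\mathrm{id})$ to
$(h,h+g,\phi)$. We use it to build $1$-forms $\Gamma^s$ on $S\times U$, vanishing
on $TU$, such that $\ost+d\Gamma^s$ is symplectic.

Since $S$ has positive genus, there is an annulus
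$Q=[0,1]_x\times\TT_y\subset\Int S$, oriented by $dx\wedge dy$, such that
$S':=S\setminus\Int Q$ is connected. Extend $(x,y)$ to a neighborhood of $Q$. Put
$\xi_0=h_0^s\circ\mu$ and $\xi_1=h_1^s\circ\mu\circ\phi^s$. Let
$\chi:[0,1]\to[0,1]$ be smooth and equal to $1$ near the endpoints, with
$\int_0^1\chi<\min\{1,\xi_1-\xi_0\}$ for all $s$ and $w$. Define
\[
B^s(x,w):=\xi_0+\int_0^x\chi+\Big(\xi_1-\xi_0-\int_0^1\chi\Big)
\frac{\int_0^x(1-\chi)}{\int_0^1(1-\chi)} .
\]
Then $\partial_xB^s>0$, so $\ost+d(B^sdy)$ is symplectic on $Q\times U$. Let
$\kappa:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$, and
put $\psi^s_x=(\phi^{s\kappa(x)})^{-1}$. The map
$(x,y,w)\mapsto(x,y,\psi^s_x(w))$ pulls $\ost$ back to $\ost+d(G^sdx)$. Here
$G^s(x,\cdot)$ is, up to sign, the Hamiltonian of $x\mapsto\psi_x^s$ composed
with $\psi^s_x$, and it vanishes for $x$ near $0$ and $1$. Hence
\[
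\Gamma^s:=G^s\,dx+B^s(x,\psi_x^s(w))\,dy
\]
makes $\ost+d\Gamma^s$ symplectic on $Q\times U$. Moreover
\begin{equation}\label{eq:germs}
\Gamma^s=(h_0^s(p)+x)\,dy\ \mbox{ near }x=0,\qquad
\Gamma^s=(h_1^s(p)+x-1)\,dy\ \mbox{ near }x=1 .
\end{equation}
On $S'$ we prescribe the germs (\ref{eq:germs}) along $\partial Q$ and the germ
$A(p)\beta$ along $\partial S$. Their integral over $\partial S'$ is
$A+h_0^s-h_1^s>0$. Lemma \ref{lem:extend}, with parameters
$(s,p)\in[0,1]\times\Delta$, extends $\Gamma^s$ over $S'$ as a positive family.

We add a linear segment at each end of this path. The form $\Gamma^0$ is a
positive family on all of $S$, and we join it linearly to $A\beta$. For the other
end, choose disjoint closed disks $D_i\subset\Int S'$. Identify each of them,
preserving orientation, with $\{\pi|z|^2\le1\}$, and let $\lambda_0$ be the
radial primitive of the standard area form. Since $A-g-\sum_iF_i>0$, Lemma
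\ref{lem:extend} on $S'\setminus\bigcup_i\Int D_i$ gives a positive family on
$S'$ which has the same germ as $\Gamma^1$ along $\partial S'$ and equals
$F_i(p)\lambda_0$ on $D_i$. We join $\Gamma^1$ linearly to this family over $S'$,
keeping it fixed over $Q$.

Along the whole path the $1$-form is fixed near $\partial S\times U$, so the
Moser vector field $Y$ vanishes there. Let $K\subset\Delta^\circ$ be a compact
set such that the Hamiltonians of $\phi^s$ are supported in $\mu^{-1}(K)$.
Outside $S\times\mu^{-1}(K)$, each $\Gamma^s$ is torus invariant and vanishes on
$TU$. There we have $dp_j(Y)=-\partial_s\Gamma^s(\partial_{\theta_j})=0$. So no
trajectory escapes, and $W(U,A\circ\mu)$ is symplectomorphic to $S\times U$ with
the final form.

On $D_i\times U$ the final form is $\ost+d(F_i\lambda_0)$. The map
$(z,w)\mapsto(w,\sqrt{F_i(\mu(w))}\,z)$ identifies this piece with
$\{(w,z)\in U\times\CC\mid\pi|z|^2\le F_i(\mu(w))\}$, whose interior contains the
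$i$-th ellipsoid.
\end{proof}

The fiber polytopes in the next subsection need not be admissible. A second use
of the rearrangement removes this assumption.

\begin{prop}\label{prop:surface}
Let $C$ be a closed connected oriented surface of positive genus with a nonempty
finite set removed. Let $\Pi\subset\R^m$ be a convex polytope containing
$\Delta^m(1)$, with interior $O$. Let $a$ be a minimum of finitely many affine
functions, with $a\ge0$ on $\Pi$. Let $\gamma_p$, $p\in O$, be a positive family
on $C$ with $\int_Cd_C\gamma_p\ge a(p)$. If $\cE$ has width $r<1$ and
$\vol(\cE)<\int_\Pi a$, then
\[
\cE\hookrightarrow(C\times O\times\TT^m,\ \ost+d\gamma).
\]
\end{prop}
\begin{proof}
By concavity, $a>0$ on $O$. The set $O$ contains a translate of $\Delta^m(r)$.
Translate $\Pi$ into $\R^m_{>0}$, and choose $R>1$ with $\Pi\subset\Delta^m(R)$.
Write $\Pi=\{l_1\ge0,\dots,l_J\ge0\}$ with $l_j$ affine and nonconstant, and put
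\[
u:=\min\{a,\ l_1/\delta,\dots,l_J/\delta\}-\delta .
\]
This function is concave on $\R^m$, and $\{u\ge0\}$ is a compact subset of $O$.
As $\delta\to0$, $\max\{u,0\}$ increases to $a$ on $O$. Fix $\delta$ so that
$\int\max\{u,0\}>\vol(\cE)$ and $u>0$ on a translate of $\Delta^m(r)$.

Take an embedded arc through the punctures of $C$. The complements of its open
disk neighborhoods exhaust $C$ up to a set of measure zero. By monotone
convergence and compactness of $\{u\ge0\}$, one of these complements $S$
satisfies $A(p):=\int_Sd_S\gamma_p>u(p)$ on $\{u\ge0\}$. By Lemma
\ref{lem:normal}(1), it suffices to embed $\cE$ into $W(\mu^{-1}(O),A\circ\mu)$.

Let $v=\cR u$, computed on $\Delta^m(R)$, and put
\[
\Delta:=\{p\in\Delta^m(R)\mid v(p)\ge\eta(2+|p|)\}.
\]
For small $\eta>0$, we have $\Delta^m(r)\subset\Delta^\circ$ by \ref{R4}, the
body $\Delta$ is admissible by \ref{R1}, and $\int_\Delta(v-\eta)>\vol(\cE)$ by
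\ref{R2}. Choose a smooth $A'$ with $v-\eta<A'<v-\eta/2$ on $\Delta$. Since
$v-\eta>0$ on $\Delta$, Lemma \ref{lem:handle} gives
$\cE\hookrightarrow W(U,A'\circ\mu)$, where $U=\mu^{-1}(\Delta^\circ)$.

Finally, Lemma \ref{lem:realize} on $\Delta^m(R)$ gives $\phi$ with
$u\circ\mu\circ\phi>v\circ\mu-\eta/2$. On $U$ the right side exceeds
$A'\circ\mu>0$. Hence $\phi(U)\subset\mu^{-1}(O)$ and
$A\circ\mu\circ\phi>A'\circ\mu$ on $U$. We conclude by Lemma
\ref{lem:normal}(2).
\end{proof}

\subsection{Degeneration to a curve}\label{sec:degeneration}

Let $\Delta$ be as in Theorem \ref{thm3}, and let $\Theta$, $g=(g_1,\dots,g_m)$
and $C$ be as in the definition of positive genus. After translating $\Delta$ and
multiplying the $g_j$ by a monomial, we may assume $0\in\Theta\subset\Delta$. For
a large integer $N$, let $V$ be the span of the monomials $z^\nu$ with
$\nu\in N\Delta\cap\Z^n$. Then
\begin{equation}\label{eq:dimV}
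\dim V=N^n\vol(\Delta)+o(N^n).
\end{equation}

\paragraph{Initial terms}
We will delete finitely many points from $C$ several times, keeping the same
notation. Choose a coordinate $\zeta$ of $(\CC^*)^n$ such that, after such a
deletion, $d\zeta\wedge dg_1\wedge\dots\wedge dg_m\neq0$ along $C$. Then $C$ is a
punctured Riemann surface of positive genus. Inverting $(\zeta,g)$ locally gives
a holomorphic map $\tau$ from a neighborhood of $C\times\{0\}\subset C\times\CC^m$
to $(\CC^*)^n$, with
\[
\tau(x,0)=x,\qquad\zeta(\tau(x,w))=\zeta(x),\qquad g(\tau(x,w))=w .
\]
It is an open embedding near any compact subset of $C\times\{0\}$. For $f\in V$,
expand
\[
f(\tau(x,w))=\sum_{\alpha\in\Z_{\ge0}^m}f_\alpha(x)w^\alpha .
\]
The coordinate vector fields of $(\zeta,g)$ are rational, so each $f_\alpha$ is a
rational function on $C$.

Fix $\kappa_1,\dots,\kappa_m\in[1,2]$ linearly independent over $\mathbb Q$, and
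order the exponents by the weight $\langle\kappa,\alpha\rangle$. Define
\[
V_\alpha:=\{f_\alpha\mid f\in V,\ f_{\alpha'}=0\mbox{ for all }\alpha'<\alpha\},
\qquad\cA:=\{\alpha\mid V_\alpha\ne0\}.
\]
The $V_\alpha$ are the graded pieces of a filtration of $V$, so
$\sum_\alpha\dim V_\alpha=\dim V$. Put $\Pi:=\conv(\cA/N)$ and
\[
K:=\tfrac1N\conv\{(\alpha,l)\in\cA\times\Z\mid0\le l\le\dim V_\alpha-1\}.
\]
Then $K=\{(p,t)\mid p\in\Pi,\ 0\le t\le a(p)\}$, where $a$ is a minimum of
finitely many affine functions.

\begin{lemma}\label{lem:volume}
We have $\Delta^m(1)\subset\Pi$ and
$\liminf_{N\to\infty}\int_\Pi a\ge\vol(\Delta)$.
\end{lemma}
\begin{proof}
If $|\alpha|\le N$, then $g^\alpha$ has exponents in
$|\alpha|\Theta\subset N\Delta$, and $g^\alpha\circ\tau=w^\alpha$. So
$\alpha\in\cA$. This proves the first statement.

A nonzero $f\in V$ is a monomial times a polynomial of degree at most $cN$, where
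$c$ depends only on $\Delta$. So $f$ vanishes to order at most $cN$ at any point
of $(\CC^*)^n$, and $f_{\alpha'}\ne0$ for some $\alpha'$ with $|\alpha'|\le cN$.
It follows that $|\alpha|\le2cN$ for all $\alpha\in\cA$. Thus $\Pi$ is bounded
independently of $N$.

The polytope $K$ contains a cone of height $\max a$ over $\Delta^m(1)$, so
$\vol(K)\ge\max a/n!$. We may therefore restrict to those $N$ for which
$\max a\le n!\vol(\Delta)$. Then $K$ lies in a fixed cube. As $NK$ contains at
least $\dim V$ lattice points, (\ref{eq:lattice}) and (\ref{eq:dimV}) give
$\int_\Pi a=\vol(K)\ge\vol(\Delta)-o(1)$.
\end{proof}

\paragraph{The limit form}
Choose a basis $\{e_{\alpha,l}\}_l$ of each $V_\alpha$. Lift these to a basis
$\{s_{\alpha,l}\}$ of $V$ such that $s_{\alpha,l}\circ\tau$ has initial term
$e_{\alpha,l}(x)w^\alpha$. Since $\#\cA=O(N^m)$, for large $N$ some
$V_{\alpha_0}$ has dimension at least two. Delete from $C$ the zeros of all
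$e_{\alpha,l}$ and the critical points of $e_{\alpha_0,1}/e_{\alpha_0,2}$. As
$\cA$ contains $0$ and the unit vectors, the functions $e_{\alpha,l}(x)w^\alpha$
now define an immersion of $C\times(\CC^*)^m$ into projective space. Hence
\[
\Phi_0:=\frac1N\log\sum_{\alpha\in\cA}H_\alpha(x)|w^\alpha|^2,\qquad
H_\alpha:=\sum_l|e_{\alpha,l}|^2,
\]
is strictly plurisubharmonic. It has the form (\ref{eq:potential}). By
(\ref{eq:legendre}),
\begin{equation}\label{eq:model}
\big(C\times(\CC^*)^m,\ dd^c\Phi_0\big)\cong
\big(C\times\Int\Pi\times\TT^m,\ \ost+d\gamma\big)
\end{equation}
for the positive family $\gamma_p=d^c\varphi_p$.

\begin{lemma}\label{lem:area}
For $p\in\Int\Pi$ we have $\int_Cdd^c\varphi_p\ge a(p)$.
\end{lemma}
\begin{proof}
By the definition of $K$, there are $\lambda_\alpha\ge0$ with sum $1$ such that
$Np=\sum\lambda_\alpha\alpha$ and $Na(p)=\sum\lambda_\alpha(\dim V_\alpha-1)$. A
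sum of positive numbers is at least any weighted geometric mean of them. So
$\Phi_0\ge\frac1N\sum\lambda_\alpha\log H_\alpha+\langle p,u\rangle$ for all $u$,
that is,
\[
\varphi_p\ge\psi:=\frac1N\sum_\alpha\lambda_\alpha\log H_\alpha .
\]
Let $\bar C$ be the smooth compactification of $C$, with a local coordinate
$\xi_j$ at each puncture. For a smooth subharmonic function $\varphi$ on $C$, the
mean $M_j(s)$ of $\varphi$ over $\{|\xi_j|^2=e^{-s}\}$ is convex in $s$. By
Stokes' theorem,
\[
\int_Cdd^c\varphi=\sum_j\lim_{s\to\infty}M_j'(s)=\sum_j\lim_{s\to\infty}M_j(s)/s .
\]
The right side is monotone in $\varphi$. Hence
$\int_Cdd^c\varphi_p\ge\int_Cdd^c\psi$.

Now $\int_Cdd^c\log H_\alpha$ is the degree of the pullback of $\mathcal O(1)$
under the map from $\bar C$ to projective space defined by the $e_{\alpha,l}$.
This line bundle has $\dim V_\alpha$ independent sections, so its degree is at
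least $\dim V_\alpha-1$. Thus $\int_Cdd^c\psi\ge a(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We prove more generally that $\cE\hookrightarrow\Int\Delta\times\TT^n$ whenever
$\cE$ has width less than $1$ and $\vol(\cE)<\vol(\Delta)$. It suffices to embed
every such $\cE$ into $O'\times\TT^n$ for every open convex neighborhood $O'$ of
$\Delta$. Indeed, we can then multiply the parameters $a_{ij}$ of $\cE$ by some
$\lambda>1$ close to $1$, take for $O'$ the dilate of $\Int\Delta$ by $\lambda$
about an interior point, and rescale.

Fix $N$ so large that $\Phi_0$ is defined, that $\int_\Pi a>\vol(\cE)$, and that
$N\Delta$ contains a lattice translate of $\Delta^n(1)$. By (\ref{eq:model}),
Lemmas \ref{lem:volume} and \ref{lem:area}, and Proposition \ref{prop:surface},
$\cE$ embeds into $(C\times(\CC^*)^m,dd^c\Phi_0)$.

For $t>0$ put
\[
\Phi_t:=\frac1N\log\sum_{\alpha,l}
\big|t^{-\langle\kappa,\alpha\rangle}s_{\alpha,l}\big|^2,\qquad
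\tau_t(x,w):=\tau(x,t^{\kappa_1}w_1,\dots,t^{\kappa_m}w_m).
\]
The space $V$ immerses $(\CC^*)^n$ into projective space, so $\Phi_t$ is strictly
plurisubharmonic on $(\CC^*)^n$. On any relatively compact open subset of
$C\times(\CC^*)^m$, the map $\tau_t$ is a holomorphic embedding for small $t$,
and $t^{-\langle\kappa,\alpha\rangle}s_{\alpha,l}\circ\tau_t\to e_{\alpha,l}w^\alpha$
in $C^\infty$. Hence $\tau_t^*dd^c\Phi_t\to dd^c\Phi_0$. By Lemma
\ref{lem:stable}, $\cE\hookrightarrow((\CC^*)^n,dd^c\Phi_t)$ for some $t>0$.

To return to a torus invariant form, we glue potentials as in \cite{WN}. Choose a
finite set $\mathcal V\subset O'$ with $\Delta\subset\Int\conv\mathcal V$. Put
$\Phi_+:=\log\sum_{v\in\mathcal V}e^{\langle v,u\rangle}$, where
$u_j=\log|z_j|^2$. Since
$\Phi_t\le\max_{p\in\Delta}\langle p,u\rangle+\mathrm{const}$, the difference
$\Phi_+-\Phi_t$ tends to $+\infty$ as $u\to\infty$. For a large constant $c$, let
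$\tilde\Phi$ be the regularized maximum of $\Phi_t+c$ and $\Phi_+$
\cite[Lemma I.5.18]{De}. It is smooth and strictly plurisubharmonic. It equals
$\Phi_t+c$ near the image of $\cE$, and it equals $\Phi_+$ outside a compact set.
Moser's argument with compact support and (\ref{eq:legendre}) give
\[
\cE\hookrightarrow((\CC^*)^n,dd^c\tilde\Phi)\cong((\CC^*)^n,dd^c\Phi_+)
\cong\Int\conv\mathcal V\times\TT^n\subset O'\times\TT^n .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:examples}
For $n\ge3$, the polytopes $\Theta_n$ and $[0,1]^n$ have positive genus.
\end{lemma}
\begin{proof}
For $\Theta_n$ take $g_1=z_n-z_1^2$, $g_2=z_2^2-z_1z_n+1$, and $g_j=z_j-1$ for
$3\le j\le n-1$. For the cube take $g_1=z_1+z_2+z_3$, $g_2=z_1z_2z_3-1$, and
$g_j=z_{j+1}-1$ for $3\le j\le n-1$. In each case the equations other than
$g_2=0$ express $z_3,\dots,z_n$ as functions of $z_1,z_2$. The remaining equation
is $z_2^2=z_1^3-1$, respectively $z_1z_2(z_1+z_2)=-1$. Both define smooth plane
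cubics. So the differentials are independent along the zero set, which has genus
one.
\end{proof}

\subsection{Toric charts of the base}

\begin{definition}
A convex body $\Delta\subset\R^m$ is a \textbf{chart} of $\Sigma$ if the
following holds for every open set $O$ with compact closure in $\Int\Delta$.
There are a symplectic embedding $O\times\TT^m\to\Sigma$ and a unitary
trivialization of $E$ over it, with fiber angle $\theta_0\in\TT$, in which
$\alpha_\nabla=d\theta_0+\sum_jp_j\,d\theta_j$.

We let $c_T(\Sigma)$ be the supremum of those $a$ for which there are charts
containing $\Delta^m(a)$ with volume arbitrarily close to $\sfd/m!$.
\end{definition}

The next lemma puts known constructions into the form we need. The second item
follows \cite{Ka,WN}.

\begin{lemma}\label{lem:charts}
\begin{enumerate}
\item For every integral symplectic form $\omega_0$ on $\Sigma$ there is $a_0>0$
with $c_T(\Sigma,N\omega_0)\ge Na_0$ for all integers $N\ge1$.
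\item If $\omega_\Sigma$ is K\"ahler, then $c_T(\Sigma)\ge\epsilon(\Sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over a contractible open subset of $\Sigma$, for any primitive $\lambda$ of
$\omega_\Sigma$, the bundle $E$ has a unitary trivialization with
$\alpha_\nabla=d\theta_0+\lambda$. We use this in both parts.

(1) By a theorem of Opshtein based on Biran's decomposition (\cite{Op,Bi2}; see
Theorem 4.1 in the arXiv version of \cite{BH}), there is an ellipsoid
$\{\sum_jp_j/a_j\le1\}$ of the same volume as $(\Sigma,\omega_0)$ such that
$\{\sum_jp_j/a_j\le t\}$ embeds into $(\Sigma,\omega_0)$ for every $t<1$. Using
the primitive $\sum_jp_jd\theta_j$, we see that the simplices
$\{p\in\R^m_{\ge0}\mid\sum_jp_j/a_j\le Nt\}$ are charts of $(\Sigma,N\omega_0)$.
Take $a_0=\min_ja_j$.

(2) Let $0<a<\epsilon(\Sigma)$. Choose $x$ and $\eta>0$ with
$(1+\eta)a<\epsilon(L,x)$. By Demailly's theorem \cite[Theorem 5.1.17]{La}, the
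largest $s$ for which $H^0(L^N)$ surjects onto the $s$-jets at $x$ satisfies
$s/N\to\epsilon(L,x)$. So for large $N$, the bundle $L^N$ is very ample and
$s\ge(1+\eta)\lceil Na\rceil$.

Choose holomorphic coordinates $w$ centered at $x$ and a local trivialization of
$L$. Order the monomials by rationally independent weights
$\kappa_j\in[1,1+\eta]$. Then $H^0(L^N)$ has a basis $\{s_\alpha\}_{\alpha\in\cA}$
in which $s_\alpha$ has initial term $w^\alpha$. If
$|\alpha|\le\lceil Na\rceil$, there is a section of the form
$w^\alpha+O(|w|^{s+1})$, and its initial term is $w^\alpha$ because
$\langle\kappa,\alpha\rangle\le s$. Hence $\Delta:=\conv(\cA/N)$ contains
$\Delta^m(a)$. A nonzero section of $L^N$ vanishes at $x$ to order at most
$NL\cdot H^{m-1}$, where $H$ is a fixed very ample class. So $\Delta$ stays in a
fixed cube. Since $\#\cA=h^0(L^N)=\sfd N^m/m!+o(N^m)$, (\ref{eq:lattice}) gives
$\vol(\Delta)\ge\sfd/m!-o(1)$.

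It remains to check that $\Delta$ is a chart. For $t>0$, the form
$\omega_t=\frac1Ndd^c\log\sum_\alpha|t^{-\langle\kappa,\alpha\rangle}s_\alpha|^2$
is K\"ahler on $\Sigma$ and cohomologous to $\omega_\Sigma$. By Moser's theorem
it is symplectomorphic to $\omega_\Sigma$. As $t\to0$, the pullbacks of
$\omega_t$ under $w_j\mapsto t^{\kappa_j}w_j$ converge on compact subsets of
$\CC^m$ to the K\"ahler form $dd^c\Phi$, where
$\Phi=\frac1N\log\sum_{\alpha\in\cA}|w^\alpha|^2$. By Lemma \ref{lem:stable},
every Euclidean ball in $(\CC^m,dd^c\Phi)$ embeds symplectically into
$(\Sigma,\omega_\Sigma)$. Now use the primitive $d^c\Phi$ and
(\ref{eq:legendre}).
\end{proof}

\begin{prop}\label{prop:bundle}
Let $m\ge2$, $b>0$ and $c:=\min\{1,c_T(\Sigma)\}$. If $\cE$ has width less than
$\min\{b,\ c(1+b)/2\}$ and $\vol(\cE)<\vol(DE_b)$, then
$\cE\hookrightarrow\Int DE_b$.
\end{prop}
\begin{proof}
Choose $a<c$ such that $r:=\min\{b,a(1+b)/2\}$ exceeds the width of $\cE$. Let
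$\Delta\supset\Delta^m(a)$ be a chart, and put $t=1+\rho^2$. Over the chart and
away from the zero section,
\[
\Omega=d(t\alpha_\nabla)=\sum_jd(tp_j)\wedge d\theta_j+d(1+b-t)\wedge d(-\theta_0).
\]
Hence every compact subset of $\Int\widehat\Delta\times\TT^n$ embeds into
$\Int DE_b$, where
\[
\widehat\Delta:=\{(tp,\ 1+b-t)\mid p\in\Delta,\ 1\le t\le1+b\}\subset\R^n .
\]
This is a convex body of volume $\vol(\Delta)((1+b)^n-1)/n$. So we can choose
$\Delta$ with $\vol(\widehat\Delta)>\vol(\cE)$.

Let $(q,q_n)\in r\Theta_n$, where $q\in\R^m$. Then $0\le q_n\le r\le b$, and
since $a\le1$,
\[
|q|\le2r-q_n\le a(1+b-q_n).
\]
Thus $r\Theta_n\subset\widehat\Delta$. By Lemma \ref{lem:examples}, we can apply
Theorem \ref{thm3}, in the form proved in Section \ref{sec:degeneration}, to
$r^{-1}\widehat\Delta$. Rescaling gives
$\cE\hookrightarrow\Int\widehat\Delta\times\TT^n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

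We first extend Chen's bound to all dimensions, by Gromov's nonsqueezing argument
\cite{Gr}. For the standard facts on holomorphic spheres, see \cite{MS}.

\begin{lemma}\label{lem:width}
If $b\le1$ and $B^{2n}(r)\hookrightarrow\Int DE_b$, then $r<b$.
\end{lemma}
\begin{proof}
Collapsing the boundary circles of $DE_b$ gives a closed symplectic sphere bundle
$\pi:X\to\Sigma$ with a section $\Sigma_\infty$, and
$X\setminus\Sigma_\infty=\Int DE_b$. Let $F$ be the fiber class. For
$A\in H_2(X,\Z)$,
\begin{equation}\label{eq:class}
\Omega(A)=\omega_\Sigma(\pi_*A)+b\,A\cdot\Sigma_\infty ,
\end{equation}
as one checks on $F$ and on classes in the zero section.

Let $J_0$ be the compatible almost complex structure which is standard on the
fibers and is lifted from a compatible structure on $\Sigma$ on the horizontal
distribution. Then $\pi$ and $\Sigma_\infty$ are holomorphic. The $J_0$-spheres in
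the class $F$ project to points, so they are the fibers. They are regular, since
their normal operator is the standard $\bar\partial$ on a trivial bundle.

Fix a neighborhood of the embedded ball with compact closure in $\Int DE_b$, and
consider the compatible $J$ which agree with $J_0$ outside it. The class $A$ of a
nonconstant $J$-sphere satisfies $A\cdot\Sigma_\infty\ge0$. If the sphere is not
contained in $\Sigma_\infty$, this is positivity of intersections. Otherwise
$\Omega(A)=(1+b)\omega_\Sigma(\pi_*A)$, and (\ref{eq:class}) gives
$A\cdot\Sigma_\infty=\omega_\Sigma(\pi_*A)>0$.

As $F\cdot\Sigma_\infty=1$, spheres in the class $F$ are simple. If a stable map
in this class had two or more nonconstant components, one of them would have
$A\cdot\Sigma_\infty=0$. By (\ref{eq:class}), its area would be a positive integer
less than $b$, which is impossible. So the spaces of $F$-spheres through the
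center of the ball are compact, also along paths of $J$. There is exactly one
such sphere for $J_0$, and by cobordism and compactness there is one for every
$J$. Take $J$ standard on the ball. By monotonicity, the sphere has area at least
$r$ inside the ball. It is not contained in the ball, so $r<\Omega(F)=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The conditions (\ref{eq:main}) are necessary by Lemma \ref{lem:width} and by
volume. Assume that they hold.

In case (a), let $C$ be $\Sigma$ minus a point. Trivialize $E$ over $C$, so that
$\alpha_\nabla=d\theta+\lambda$ with $d\lambda=\omega_\Sigma$. With $p=\rho^2$,
we have $\Omega=dp\wedge d\theta+d((1+p)\lambda)$ on $C\times(0,1)\times\TT$.
Proposition \ref{prop:surface}, with $\Pi=[0,1]$ and $a(p)=(1+p)\sfd$, gives the
packing.

In case (b), $\epsilon(\Sigma)\ge1$ by the theorem of Ein and Lazarsfeld
\cite{EL}. So in cases (b), (c) and (d), Lemma \ref{lem:charts} gives
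$c_T(\Sigma)\ge1$. Now apply Proposition \ref{prop:bundle} with $b=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{lem:charts}(1), $c=\min\{1,c_T(\Sigma)\}$ is positive. If
$b\le c/(2-c)$, then $b\le1$ and $b\le c(1+b)/2$. The criterion then follows from
Lemma \ref{lem:width} and Proposition \ref{prop:bundle}. In the K\"ahler case,
$\epsilon(\Sigma)\ge1/m$ by \cite{EKL}. Hence $c\ge1/m$ and
$c/(2-c)\ge1/(2m-1)$.
\end{proof}

\begin{remark}
The packings were constructed for ellipsoids. Therefore Theorem \ref{thm1} also
holds for ellipsoids with parameters $(r_i,\dots,r_i,s_i)$, $s_i\ge r_i$, with
$r_i^ms_i$ in place of $r_i^n$.
\end{remark}

\section{Proof of Theorem \ref{thm4} and Theorem \ref{thm5}}

\subsection{Polydisks and closed manifolds}

\begin{proof}[Proof of Theorem \ref{thm4}]
(1) The conditions are necessary by nonsqueezing and volume. The open polydisk
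contains $\Int\Delta\times\TT^n$ for $\Delta=\prod_j[0,a_j]$, and $\Delta$
contains $a_1[0,1]^n$. So they are sufficient by Theorem \ref{thm3} and Lemma
\ref{lem:examples}.

(2) Suppose that $\max_ir_i<c_T(\Sigma)/2$ and $\sum_ir_i^m<\sfd$. Choose a chart
$\Delta\supset\Delta^m(a)$ with $a>2\max_ir_i$ and
$m!\vol(\Delta)>\sum_ir_i^m$. Since $\Delta^m(a)\supset\frac a2\Theta_m$, Theorem
\ref{thm3} in dimension $m$ embeds the balls into $\Int\Delta\times\TT^m$. The
image is compact, so the balls embed into $\Sigma$. Lemma \ref{lem:charts} gives
the stated values of $r_0$.
\end{proof}

\subsection{Sphere case}

We use two standard facts which go back to McDuff \cite{Mc}; see also \cite{We}
and \cite[Section 3]{LW}. Let $S$ be an embedded symplectic sphere with
$S\cdot S\ge-1$ in a closed connected symplectic four-manifold $(M,\omega)$.
\begin{enumerate}[label=\textbf{S.\arabic*}]
\item\label{S1} If $\omega'$ is joined to $\omega$ by a path of symplectic forms,
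then $[S]$ is represented by an embedded $J$-holomorphic sphere for generic
$\omega'$-compatible $J$. One may require $J$ to make a given collection of
disjoint $\omega'$-symplectic exceptional spheres holomorphic.
\item\label{S2} Every embedded $\omega$-symplectic sphere homologous to $S$ is
Hamiltonian isotopic to $S$.
\end{enumerate}
Both hold because the spheres in the class $[S]$ through $S\cdot S+1$ points are
embedded and automatically regular, and do not degenerate in generic
one-parameter families.

\begin{proof}[Proof of Theorem \ref{thm5}]
Here $\Sigma_\infty\subset X$ is a sphere of square $\sfd$ and area $2\sfd$. Take
a ball packing of $X$. After a Hamiltonian isotopy, the centers of the balls avoid
$\Sigma_\infty$. Let $\widetilde X$ be the symplectic blow-up along the balls,
with exceptional spheres $E_1,\dots,E_k$. The complement of these spheres is
symplectomorphic to the complement of the balls in $X$.

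Shrinking the balls deforms the symplectic form of $\widetilde X$, and once they
are small, $\Sigma_\infty$ is an embedded symplectic sphere in $\widetilde X$. By
\ref{S1}, for the original form the class $[\Sigma_\infty]$ is represented by an
embedded $J$-sphere $S$, where the $E_i$ are also $J$-holomorphic. Since
$S\cdot E_i=0$, the sphere $S$ is disjoint from the $E_i$. So it is a symplectic
sphere in $X$ which avoids the balls. By \ref{S2}, a symplectomorphism of $X$
takes $S$ to $\Sigma_\infty$. It moves the balls into
$X\setminus\Sigma_\infty=\Int DE$. The converse is clear.

Smoothing the union of $\Sigma_\infty$ and $\sfd$ fibers gives an embedded
symplectic sphere whose square and area both equal $3\sfd$. Blowing up $3\sfd+1$
points on it gives an exceptional sphere in the class
$[\Sigma_\infty]+\sfd F-E_1-\dots-E_{3\sfd+1}$. The blow-up along any $3\sfd+1$
balls is a deformation of this blow-up. By \ref{S1}, the class has positive area
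there, so $\sum_ir_i<3\sfd$. In particular, $3\sfd+1$ balls of capacity
$3\sfd/(3\sfd+1)$ satisfy (\ref{eq:main}) but do not embed.
\end{proof}

\end{document}
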